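\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pr}{pr}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\calp}{\mathcal{P}}

\title[Lattices, dense projections, and simplicity]{Lattices in a product of trees, dense projections, and simplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{20E08, 22E40, 20E32}

\begin{document}

\begin{abstract}
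For any two locally finite regular trees of valence at least three, we construct a lattice in the product of their full automorphism groups whose projection to each factor is dense. There are continuum many such lattices, all finitely generated and of the same covolume. If the valences are at least six and seven, they can be chosen to have a simple subgroup of index four.
\end{abstract}

\maketitle

\section{Introduction}

A lattice in a product of two locally compact groups is usually called irreducible when both of its projections are dense. This is the hypothesis of Shalom's rigidity theorems \cite{Sha} and of the normal subgroup theorem of Bader and Shalom \cite{BS}. The first product to consider outside the world of algebraic groups is $\Aut(T_m)\times\Aut(T_n)$, where $T_m$ is the $m$-regular tree. Here one meets a basic obstruction, found by Burger, Mozes and Zimmer \cite{BM,BMZ}: a \emph{uniform} lattice never projects densely. Indeed, the stabiliser in such a lattice of a vertex $v\in T_m$ is finitely generated, whereas the signs of the actions on the spheres about $v$ map $\Aut(T_m)_v$ onto $(\ZZ/2)^{\mathbb N}$. The theory has therefore been developed inside the closures of the projections, which are proper subgroups and can be hard to identify (see \cite{Rad} and the survey \cite{Cap}).

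This leaves the question of whether $\Aut(T_m)\times\Aut(T_n)$ contains any lattice with dense projections at all. The combinatorial constructions of lattices in products of trees, from \cite{BM,Wise} to the recent \cite{CV}, give uniform lattices. The standard non-uniform examples are arithmetic groups over function fields and twin tree lattices \cite{CG,Rem}, some of which are simple by work of Caprace and R\'emy \cite{CR}. As far as we are aware, none of these has been shown to project densely, and the question was open for every pair $(m,n)$. We answer it for all pairs.

\begin{thmx}[Theorem~\ref{thm.dense}]\label{thmx.dense}
For all $m,n\geq3$ the group $\Aut(T_m)\times\Aut(T_n)$ contains a finitely generated lattice whose projections to both factors are dense. In fact it contains $2^{\aleph_0}$ such lattices which have the same covolume and are pairwise not abstractly commensurable.
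\end{thmx}

In particular, Wang's finiteness theorem for irreducible lattices of bounded covolume \cite{Wang} has no analogue for these groups. Let $\Aut(T_m)^+$ denote the subgroup of index two preserving the bipartition of $T_m$.

\begin{thmx}[Theorem~\ref{thm.simple}]\label{thmx.simple}
For all $m\geq6$ and $n\geq7$ the group $\Aut(T_m)^+\times\Aut(T_n)^+$ contains $2^{\aleph_0}$ pairwise non-isomorphic finitely generated simple lattices with dense projections.
\end{thmx}

Our starting point is a construction of Hughes \cite{Hug}, who credits the underlying idea to Cornulier. He enlarges a simple lattice $\Lambda$ in a product of trees by attaching finite groups in a twisted way, so that the result is again a lattice and is normally generated by $\Lambda$. As $\Lambda$ dies in every finite quotient, so does the whole group. We attach an infinite tower of finite groups to a finite square complex. The twisting inside the tower produces transpositions on spheres of every radius, which overcomes the sign obstruction. For Theorem~\ref{thmx.simple} we run Hughes's normal generation argument with amenable quotients in place of finite ones. Because of this we need only the amenability half of the Bader--Shalom theorem, which holds for arbitrary lattices.

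The tower is modelled on the cusp of a twin tree lattice. Commutation relations of the kind we impose on it were used by Tits to construct trivalent Moufang twin trees; see \cite{GHM}. We close off the cusp in a different way, which makes the lattice vertex-transitive and locally symmetric on both trees.

\section{Definitions}\label{sec.defns}

We normalise Haar measure on $\Aut(T_m)\times\Aut(T_n)$ so that the stabiliser of a vertex of $T_m\times T_n$ has measure $1$. A subgroup $\Gamma$ is discrete exactly when its vertex stabilisers $\Gamma_v$ are finite. Its covolume is then $\sum 1/|\Gamma_v|$, the sum being over representatives of the vertex orbits, and $\Gamma$ is a \emph{lattice} if this sum converges. For $m\geq3$ the group $\Aut(T_m)^+$ is simple \cite{Tits}.

Our graphs of groups may have \emph{half-edges}. To attach a half-edge $a$ at a vertex $o$ with group $U_o$ is to amalgamate $U_o\times\langle a\mid a^2\rangle$ along $U_o$. In the Bass--Serre tree we erase the resulting vertices of valence two, so each vertex above $o$ meets exactly one edge above $a$. We compute in the fundamental groupoid and read paths from left to right.

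Let $A$ and $B$ be finite sets. A \emph{box} is a subset $\{a,a'\}\times\{b,b'\}$ of $A\times B$, where $a=a'$ and $b=b'$ are allowed. Its \emph{relator} is $aba'b'$. All four letters will be involutions, so this word is well defined up to inversion and cyclic permutation. A \emph{box partition} is a partition of $A\times B$ into boxes; these are the structure sets of \cite{LLM}.

The following two results are used only in Section~\ref{sec.simple}.

\begin{thm}[{Radu \cite[Section~5]{Rad}; see also \cite[Section~4]{Cap}}]\label{thm.radu}
There is a box partition of $A\times B$, with $|A|=4$ and $|B|=5$, having the following property. Let $\Delta$ be the group generated by the involutions $A\sqcup B$ subject to the relators of the boxes. Let $\Lambda$ be the kernel of the map $\Delta\to(\ZZ/2)^2$ which counts the letters from $A$ and from $B$. Then $\Lambda$ is simple and splits as $F_3\ast_{F_{11}}F_3$. In particular, $\Lambda$ is not amenable.
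\end{thm}

\begin{thm}[{Bader--Shalom \cite[Theorem~1.3]{BS}}]\label{thm.BS}
Let $\Gamma$ be a lattice with dense projections in a product $G_1\times G_2$ of second countable locally compact groups, and let $N\trianglelefteq\Gamma$. If both groups $G_i/\overline{\pr_i(N)}$ are amenable, then so is $\Gamma/N$.
\end{thm}

\section{Products of trees and dense subgroups}\label{sec.general}

This section contains two general criteria. The first is the usual link condition for a square complex of groups (compare \cite[Chapter~III.$\mathcal C$]{BH}), in a form which has a short direct proof.

Let $\calt$ be a tree whose edges are divided into \emph{horizontal} and \emph{vertical} ones, with $m$ horizontal and $n$ vertical edges at each vertex. A \emph{corner} is an oriented path of length two containing one edge of each kind.

\begin{prop}\label{prop.squares}
Let $\Pi$ act faithfully on $\calt$, preserving both kinds of edge. Let $\calr\subset\Pi$ be closed under conjugation and inversion, and suppose that
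\begin{enumerate}[(i)]
\item each element of $\calr$ translates by $4$ along an axis whose edges are alternately horizontal and vertical;
\item each corner lies on the oriented axis of exactly one element of $\calr$.
\end{enumerate}
Then $N=\langle\calr\rangle$ acts freely on $\calt$ and $N\backslash\calt$ is the $1$-skeleton of $T_m\times T_n$. Hence $\Pi/N$ acts on $T_m\times T_n$, preserving the factors, with the same vertex orbits and vertex stabilisers as $\Pi$ has on $\calt$.
\end{prop}

\begin{proof}
Fix any vertex $v$ and consider the finite edge paths starting at $v$. Suppose such a path contains a corner $(w_0,w_1,w_2)$. Let $r\in\calr$ be given by (ii), and write its axis as $(w_i)_{i\in\ZZ}$, so that $rw_i=w_{i+4}$. To \emph{flip} the corner is to make the replacement
\[(\dots,w_0,w_1,w_2,\mathbf z)\longmapsto(\dots,w_0,w_{-1},w_{-2},r^{-1}\mathbf z),\]
where $\mathbf z$ is the rest of the path. The new corner belongs to $r^{-1}$, so flipping it restores the original path.

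We rewrite paths by deleting backtracks and by flipping corners whose first edge is vertical. Each move either shortens the path or moves a horizontal edge forward past a vertical one, so the process terminates. We check that it is locally confluent. Moves on disjoint sets of edges commute, because $\calr$ is closed under conjugation. Two overlapping deletions give the same result, and two of our flips cannot overlap. There remain two overlaps of a flip with a deletion. In each, flipping twice and then deleting agrees with deleting at once:
\begin{align*}
(w_0,w_1,w_2,w_1,\mathbf z)&\mapsto(w_0,w_{-1},w_{-2},w_{-3},r^{-1}\mathbf z)\\
&\mapsto(w_0,w_{-1},w_0,w_1,\mathbf z)\mapsto(w_0,w_1,\mathbf z),\\
(w_1,w_0,w_1,w_2,\mathbf z)&\mapsto(w_1,w_0,w_{-1},w_{-2},r^{-1}\mathbf z)\\
&\mapsto(w_1,w_2,w_3,w_2,\mathbf z)\mapsto(w_1,w_2,\mathbf z).
\end{align*}
By Newman's lemma, every class of the equivalence relation generated by the moves contains exactly one path which cannot be rewritten.

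Paths with the same endpoint are equivalent. Given a vertex $w$ and $r\in\calr$, we can choose a path to $w$ through a corner on the oriented axis of $r$, and flipping it gives a path to $r^{-1}w$. So paths with endpoints in the same $N$-orbit are equivalent. Paths of length at most one cannot be rewritten, and therefore $v$ and its neighbours lie in distinct $N$-orbits. This holds for every $v$. It follows that an element of $N$ fixing a vertex fixes all of $\calt$, so $N$ acts freely, and that $N\backslash\calt$ is a simplicial graph.

The axis of an element of $\calr$ maps onto an embedded $4$-cycle of $N\backslash\calt$. Fill each such cycle with one square. The resulting complex is simply connected since $\calr$ generates $N$. By (ii), every vertex link is the complete bipartite graph on the $m$ horizontal and $n$ vertical edges. Such a complex is $T_m\times T_n$ \cite{BM,Wise}.
\end{proof}

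We write $B(v,r)$ for the closed ball of radius $r$ about $v$.

\begin{lemma}\label{lem.dense}
Let $G\leq\Aut(T_m)$ be vertex-transitive, and suppose a vertex stabiliser induces $\Sym(m)$ on the adjacent edges. Suppose that for each $r\geq1$ there are a vertex $v$ and an element of $G$ which acts on $B(v,r+1)$ as the transposition of two leaves with a common neighbour. Then $G$ is dense in $\Aut(T_m)$.
\end{lemma}

\begin{proof}
It suffices to show that $G_v$ induces $\Aut(B(v,r))$ for all $v$ and $r\geq1$. This holds for $r=1$; assume it holds for $r$. Consider the quadruples $(v,u,w,w')$ in which $d(v,u)=r$ and $w\neq w'$ are neighbours of $u$ at distance $r+1$ from $v$. Each lies in $B(u,r)$, so $G$ permutes them transitively. Conjugating the given element, we find that $G_v$ induces on $B(v,r+1)$ every transposition of two leaves with a common neighbour. These generate the kernel of $\Aut(B(v,r+1))\to\Aut(B(v,r))$, which completes the induction.
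\end{proof}

\section{Lattices with dense projections}\label{sec.examples}

Fix $m,n\geq3$ and two disjoint infinite subsets $J_1,J_2$ of $\{4,8,16,32,\dots\}$.

We begin with the finite groups. Let $E$ and $Z$ be the $\FF_2$-vector spaces with bases $(\varepsilon_i)_{i\in2\ZZ}$ and $(\varepsilon_i)_{i\in2\ZZ+1}$. Define a bilinear map $\beta\colon E\times E\to Z$ by
\[\beta(\varepsilon_i,\varepsilon_{i+j})=\begin{cases}\varepsilon_{i+1}&\text{if }j\in J_1,\\ \varepsilon_{i+j-1}&\text{if }j\in J_2,\\0&\text{otherwise.}\end{cases}\]
Let $U$ be the group $E\times Z$ with product $(u,z)(u',z')=(u+u',z+z'+\beta(u,u'))$, and let $l_i\in U$ be the involution corresponding to $\varepsilon_i$. Any two of the $l_i$ commute, except that for even $i$ we have
\begin{equation}\label{eqn.comm}
[l_i,l_{i+j}]=l_{i+1}\quad(j\in J_1),\qquad [l_i,l_{i+j}]=l_{i+j-1}\quad(j\in J_2).
\end{equation}
For $p\leq q$ the subgroup $U_{p,q}=\langle l_i : p\leq i<q\rangle$ has order $2^{q-p}$. The shift $l_i\mapsto l_{i+2}$ is an automorphism of $U$.

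Next we define a graph of groups. It has a vertex $[p,q]$ with group $U_{p,q}$ for all integers $p\leq q$, where $[p,q]$ is identified with $[p+2,q+2]$ by means of the shift. We call $q-p$ the \emph{level} of the vertex. There are two vertices on each level, and those on level $0$ have trivial groups. The edges are as follows.
\begin{itemize}
\item From each $[p,q]$ there is a horizontal edge $e$ to $[p-1,q]$ and a vertical edge $f$ to $[p,q+1]$. Both have edge group $U_{p,q}$, attached by inclusions.
\item At each vertex there are horizontal half-edges $a_1,\dots,a_{m-3}$ and vertical half-edges $b_1,\dots,b_{n-3}$.
\item At each vertex of level $0$ there is a further horizontal half-edge $a_0$ and a further vertical half-edge $b_0$.
\item The vertices $[0,0]$ and $[1,1]$ are joined by a horizontal edge $x$ and a vertical edge $y$. We use the same letter for both orientations, so $x^2=y^2=1$.
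\end{itemize}
A word in these letters and the $l_i$ describes a path once its initial vertex is given. Let $\Pi$ be the fundamental group based at $[0,0]$ and let $\calt$ be the Bass--Serre tree. Above a vertex $[p,q]$ of positive level, the horizontal edges leaving a vertex of $\calt$ are $e$, the two \emph{downward} edges $e^{-1}$ and $l_pe^{-1}$, and $a_1,\dots,a_{m-3}$. On level $0$ they are $e,x,a_0,\dots,a_{m-3}$. In both cases there are $m$ of them. Likewise there are $n$ vertical edges, the downward ones being $f^{-1}$ and $l_{q-1}f^{-1}$.

Finally, at each vertex $o$ choose a box partition $\calp_o$ of the set of pairs $(a_i,b_j)$ of half-edges at $o$. Join $a$ to $a'$, and $b$ to $b'$, whenever $\{a,a'\}\times\{b,b'\}$ is a box of some $\calp_o$. We require the family $(\calp_o)$ to be \emph{connected}, meaning that the resulting graphs on $\{a_0,\dots,a_{m-3}\}$ and $\{b_0,\dots,b_{n-3}\}$ are connected. Such a family exists for all $m,n\geq3$. For example, at $[p,p]$ take the disjoint boxes
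\[\{a_i,a_{i+1}\}\times\{b_0\}\ \ (i\equiv p \bmod 2),\qquad\{a_0\}\times\{b_j,b_{j+1}\}\ \ (j\not\equiv p \bmod 2),\]
and let all other boxes, at all vertices, be singletons.

Let $\Gamma$ be the quotient of $\Pi$ by the following closed paths, in which $i,j\geq1$:
\begin{enumerate}[label=(R\arabic*)]
\item $efe^{-1}f^{-1}$, from every vertex;
\item $a_ifa_if^{-1}$ and $b_jeb_je^{-1}$, from every vertex;
\item the relators of the boxes of $\calp_o$, from every vertex $o$;
\item $a_0\,y\,e\,f^{-1}$ and $x\,b_0\,e\,l_p\,f^{-1}$, from $[p,p]$ for $p=0,1$;
\item $(xy)^2$, $(a_iy)^2$ and $(xb_j)^2$, from both vertices of level $0$.
\end{enumerate}
In (R4) the first two letters lead from $[p,p]$ to $[p+1,p+1]$, and $e$ then leads to $[p,p+1]$, whose group is $\langle l_p\rangle$.

\begin{prop}\label{prop.lattice}
The group $\Gamma$ is a finitely generated lattice of covolume $4$ in $\Aut(T_m)\times\Aut(T_n)$.
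\end{prop}

\begin{proof}
Let $\calr\subset\Pi$ consist of the conjugates of the relators and their inverses. Condition (i) of Proposition~\ref{prop.squares} is clear. For (ii), the tables below record the relator in which a given horizontal and vertical edge meet. The left table is for positive level and the right table is for level $0$. A downward edge is denoted by $\downarrow$, and $i,j\geq1$.
\[
\begin{array}{c|ccc}
 & f & \downarrow & b_j\\ \hline
e & \mathrm{R1} & \mathrm{R1} & \mathrm{R2}\\
\downarrow & \mathrm{R1} & \ast & \mathrm{R2}\\
a_i & \mathrm{R2} & \mathrm{R2} & \mathrm{R3}
\end{array}
\qquad\qquad
\begin{array}{c|cccc}
 & f & y & b_0 & b_j\\ \hline
e & \mathrm{R1} & \mathrm{R4} & \mathrm{R4} & \mathrm{R2}\\
x & \mathrm{R4} & \mathrm{R5} & \mathrm{R4} & \mathrm{R5}\\
a_0 & \mathrm{R4} & \mathrm{R4} & \mathrm{R3} & \mathrm{R3}\\
a_i & \mathrm{R2} & \mathrm{R5} & \mathrm{R3} & \mathrm{R3}
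\end{array}
\]
Each entry other than $\ast$ describes one orbit of the vertex group on pairs of edges. The entry $\ast$ stands for four pairs. If $q-p\geq2$, then $U_{p,q}$ is transitive on them with stabiliser $U_{p+1,q-1}$, and they occur in the relator (R1) from $[p+1,q-1]$. If $q-p=1$, they form two free orbits, one for each relator (R4) from $[p,p]$.

Thus each orbit of corners determines a unique word among the cyclic permutations of the relators and their inverses. In every case the stabiliser of the corner is the group at a vertex of least level on the relator, and this group commutes with the relator. So each corner determines a unique element of $\calr$, which is (ii).

The vertex groups on level $0$ are trivial, so $\Pi$ acts faithfully on $\calt$. Proposition~\ref{prop.squares} gives an action of $\Gamma$ on $T_m\times T_n$, which is faithful for the same reason. The covolume is $2\sum_{k\geq0}2^{-k}=4$.

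We claim that $\Gamma$ is generated by closed paths in the finite graph spanned by the two vertices of level $0$. Connect each $[p,q]$ to level $0$ by the path $f^{q-p}$ from $[p,p]$. We must express each generator of the groupoid, with its ends connected in this way, as a path on level $0$. For $f$ there is nothing to do. For $e$ we have $f^kef^{-k-1}=ef^{-1}=ya_0$, by (R1) and (R4). By (R2), the letter $a_i$ on level $k$ equals $f^{-k}a_if^k$ and the letter $b_j$ on level $k$ equals $e^{-k}b_je^k$, where the middle letters are on level $0$. Lastly, any $l_i\in U_{p,q}$ is conjugate by a word in $e$ and $f$ to the element $l_i$ at $[i,i+1]$, and this equals $f^{-1}xb_0e$ by (R4). The claim follows.
\end{proof}

\begin{prop}\label{prop.dense}
Both projections of $\Gamma$ are dense.
\end{prop}

\begin{proof}
We verify the three hypotheses of Lemma~\ref{lem.dense} for the horizontal tree $T_m$.

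\emph{Transitivity.} The vertices of $T_m$ correspond to the vertical copies of $T_n$ in the product. So their orbits correspond to the components of the vertical subgraph of our graph of groups. The edges $f$ and $y$ make this subgraph connected.

\emph{The local action.} The squares along a vertical edge identify the horizontal edges at its two ends. A closed vertical path at $[0,0]$ therefore induces a permutation of the labels $e,x,a_0,\dots,a_{m-3}$. These permutations make up the group $F$ induced by a vertex stabiliser of $T_m$ on the adjacent edges.

By (R4), the edge $f$ from $[p,p]$ carries $a_0$ and $x$ to the two downward edges. The element $l_p$ exchanges these and fixes the others, so $fl_pf^{-1}$ induces the transposition $(a_0\ x)$. By (R4) and (R5), the edge $y$ acts on the labels as $(e\ a_0)$. Hence $F$ contains $(a_0\ x)$, induced by $fl_0f^{-1}$, and $(e\ x)$, induced by $yfl_1f^{-1}y$. It then contains $(e\ a_0)$, and so it also contains the permutations of the labels induced by closed vertical paths at $[1,1]$.

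If $\{a,a'\}\times\{b,b'\}$ is a box at $[p,q]$, then $f^{q-p}bf^{p-q}$ induces a permutation which takes $a$ to $a'$ and preserves $\{e,x\}$. After composing with $(e\ x)$ if necessary, it fixes $e$. The family $(\calp_o)$ is connected, so all the $a_i$ lie in one orbit of the stabiliser of $e$ in $F$. Thus $F$ contains every transposition which moves $e$, and $F=\Sym(m)$.

\emph{Transpositions on large spheres.} Let $r\geq1$ and choose $j\in J_1$ with $j>4r$. Let $v$ be a vertex of $T_m\times T_n$ above $[r-1,j+1]$, and identify $T_m$ with the horizontal tree through $v$. We determine the action on $B(v,r+1)$ of the element $l_j$ of the stabiliser $U_{r-1,j+1}$.

A horizontal path from $v$ of length at most $r+1$ takes each of its steps from a vertex above some $[s,j+1]$ with $-1\leq s\leq2r-1$. All of these have positive level. An element $u\in U_{s,j+1}$ fixes the edges $e$ and $a_i$, and $ue=eu$ and $ua_i=a_iu$. If $u\notin U_{s+1,j+1}$, then $u$ exchanges the two downward edges. Otherwise it fixes both, and
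\[u\,e^{-1}=e^{-1}\,u,\qquad u\,(l_se^{-1})=(l_se^{-1})\,(l_sul_s).\]
For $s$ in the above range we have $j/2<j-s\leq j+1$, so $j-s$ is a power of two only when $s=0$. By \eqref{eqn.comm}, $l_j$ commutes with $l_s$ for $s\neq0$, while $l_0l_jl_0=l_jl_1$. The element $l_1$ is central.

Consequently, as we push $l_j$ along the path, it is always equal to $l_j$ or $l_jl_1$, and it changes only at a step $l_0e^{-1}$ from $[0,j+1]$. It fixes the next edge unless it currently equals $l_jl_1$ and that edge leads downward from $[1,j+1]$. To arrive at this situation we need at least $r-1$ steps to reach $[0,j+1]$, followed by the step $l_0e^{-1}$. So the only vertices of $B(v,r+1)$ moved by $l_j$ are the endpoints of the two reduced paths
\[e^{r-1}\,(l_0e^{-1})\,e^{-1}\qquad\text{and}\qquad e^{r-1}\,(l_0e^{-1})\,(l_1e^{-1}),\]
and these are exchanged. They are leaves with a common neighbour, as required.

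Hence the projection to $\Aut(T_m)$ is dense. The substitution
\[[p,q]\leftrightarrow[1-q,1-p],\quad l_i\leftrightarrow l_{-i},\quad e\leftrightarrow f,\quad x\leftrightarrow y,\quad a_i\leftrightarrow b_i\]
exchanges $m$ with $n$ and $J_1$ with $J_2$. It preserves the form of the relators, except that the factor $l_p$ moves to the other word in (R4). The argument above does not depend on which word carries this factor, so it applies to $T_n$ as well.
\end{proof}

\begin{thm}[Theorem~\ref{thmx.dense}]\label{thm.dense}
The group $\Gamma$ is a finitely generated lattice of covolume $4$ with dense projections in $\Aut(T_m)\times\Aut(T_n)$. For a fixed connected family $(\calp_o)$, varying $J_1$ and $J_2$ yields $2^{\aleph_0}$ abstract commensurability classes of groups.
\end{thm}

\begin{proof}
The first statement is Propositions~\ref{prop.lattice} and~\ref{prop.dense}. In the proof of Proposition~\ref{prop.lattice}, neither the finite generating set nor the rewriting of paths in terms of it depends on $J_1$ and $J_2$. So for each even $j>0$, one word in the generators represents $f^{j+1}[l_0,l_j]f^{-j-1}$ in all of our groups. Since the vertex groups embed in $\Gamma$, this word is non-trivial exactly when $j\in J_1\cup J_2$. We therefore obtain $2^{\aleph_0}$ different marked groups. A finitely generated group has only countably many finite generating tuples. It has countably many subgroups of finite index and, up to isomorphism, countably many finite extensions. So each commensurability class accounts for only countably many of the marked groups.
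\end{proof}

\section{Simple lattices}\label{sec.simple}

Now let $m\geq6$ and $n\geq7$. We choose the box partitions as follows.
\begin{itemize}
\item At both vertices of level $0$, use the partition from Theorem~\ref{thm.radu} on the set $\{a_0,\dots,a_3\}\times\{b_0,\dots,b_4\}$.
\item For $4\leq i\leq m-3$, use the box $\{a_1,a_i\}\times\{b_1\}$ at $[0,i]$.
\item For $5\leq j\leq n-3$, use the box $\{a_1\}\times\{b_1,b_j\}$ at $[1,j]$.
\end{itemize}
All other boxes are singletons. Radu's partition connects $a_0,\dots,a_3$ and connects $b_0,\dots,b_4$. Otherwise $\Delta$ would map onto $(\ZZ/2)^3$, which is impossible since $\Lambda$ is an infinite simple subgroup of index $4$. So our family is connected and Section~\ref{sec.examples} applies.

Let $\Gamma^+=\Gamma\cap(\Aut(T_m)^+\times\Aut(T_n)^+)$. It consists of the closed paths with an even number of edges of each kind, and has index $4$ in $\Gamma$. Each vertex of level $0$ gives a homomorphism $\Delta\to\Gamma$, well defined up to conjugacy, which takes $\Lambda$ into $\Gamma^+$. Let $M$ be the normal closure in $\Gamma$ of the two images of $\Lambda$.

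\begin{lemma}\label{lem.normal}
We have $M=\Gamma^+$.
\end{lemma}

\begin{proof}
We compute in the groupoid modulo $M$. At each vertex of level $0$ we have $a_0=\dots=a_3$ and $b_0=\dots=b_4$. Call these common values $a$ and $b$; they commute. By (R2) and (R5), an equality between two of $a_1,\dots,a_{m-3}$ passes along the edges $f$ and $y$, so if it holds at one vertex then it holds at all. In particular $a_1=a_2$ everywhere. For $i\geq4$, the letter $b_1$ at $[0,i]$ conjugates $a_1$ to $a_i$ and commutes with $a_2$, so $a_i=a_2$. Thus at each vertex all the $a_i$ have a common value $a$. In the same way, using $e$ and $x$, all the $b_j$ have a common value $b$.

The relators (R4) now read
\begin{equation}\label{eqn.closing}
aye=f=xbel_p\qquad\text{from }[p,p].
\end{equation}
The letter $a$ commutes with $y$, $f$, $b$ and $l_p$. The first equality shows that it commutes with this edge $e$, and the second then shows that it commutes with $x$. Likewise $b$ commutes with $x$, $e$, $a$ and $l_p$, hence with $f$, and hence with $y$. By the proof of Proposition~\ref{prop.lattice}, $\Gamma$ is generated by closed paths on level $0$. So $\Gamma/M$ is an abelian group generated by $a$, $b$ and $xy$.

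By \eqref{eqn.comm} the element $l_1$ is a commutator, so it is trivial modulo $M$. Taking $p=1$ in \eqref{eqn.closing} gives $ay=xb$, whence $xy=ab$. Therefore $|\Gamma/M|\leq4$, and since $M\leq\Gamma^+$ the lemma follows.
\end{proof}

The final step below is the argument of Hughes and Cornulier \cite[Section~4]{Hug}, applied to amenable quotients.

\begin{thm}[Theorem~\ref{thmx.simple}]\label{thm.simple}
The group $\Gamma^+$ is a finitely generated simple lattice with dense projections in $\Aut(T_m)^+\times\Aut(T_n)^+$. Varying $J_1$ and $J_2$ yields $2^{\aleph_0}$ isomorphism classes of such groups.
\end{thm}

\begin{proof}
Write $G_1=\Aut(T_m)^+$ and $G_2=\Aut(T_n)^+$. By Theorem~\ref{thm.dense}, $\Gamma^+$ is a finitely generated lattice in $G_1\times G_2$, and there are $2^{\aleph_0}$ isomorphism classes. The closure of $\pr_i(\Gamma^+)$ has finite index in the infinite simple group $G_i$, so it equals $G_i$.

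The kernel of $\pr_1$ on $\Gamma^+$ is a discrete subgroup of $G_2$ whose normaliser is closed and dense. It is therefore normal in the non-discrete simple group $G_2$, and so it is trivial. Similarly $\pr_2$ is injective on $\Gamma^+$.

Let $N$ be a non-trivial normal subgroup of $\Gamma^+$. Then $\overline{\pr_i(N)}$ is a non-trivial normal subgroup of $G_i$, and so equals $G_i$. By Theorem~\ref{thm.BS}, the group $\Gamma^+/N$ is amenable. As $\Lambda$ is simple and not amenable, every homomorphism $\Lambda\to\Gamma^+/N$ is trivial. Hence $N$ contains all $\Gamma$-conjugates of the two images of $\Lambda$. Lemma~\ref{lem.normal} gives $N=\Gamma^+$.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{thm.dense} shows that a solution to the word problem in $\Gamma$ decides membership in $J_1\cup J_2$. If this set is not recursive, then $\Gamma^+$ is a finitely generated simple lattice with dense projections and unsolvable word problem.
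\end{remark}

All of the lattices $\Gamma$ have the same covolume, and we do not know which values can occur in general.

\begin{question}
Can a lattice with dense projections in $\Aut(T_m)\times\Aut(T_n)$ have irrational covolume?
\end{question}

\end{document}
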